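\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cl}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textit{\roman{enumi})}}

\begin{document}

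\title{\bf On the Equivalence of Euclidean and Light-Front Quantization of the $\phi^4_2$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The weakly coupled $\phi^4_2$ model is shown to be unitarily equivalent to its light-front version. It has the wedge algebra and the vacuum of the free field, and differs from it only by a semigroup of Longo-Witten endomorphisms, generated by the light-front Hamiltonian. This deformation scheme therefore contains strictly local massive models with particle production.
\end{abstract}

\noindent{\small {\bf Keywords:} deformations of quantum field theories, light-front quantization, constructive field theory, modular theory}

\section{Deformations of QFTs on a light ray}

A quantum field theory on two-dimensional Minkowski space can be described by the von Neumann algebra of a wedge, the translations, and the vacuum \cite{Borchers}. Models can therefore be built by deforming these data. Usually one keeps the translations and changes the algebra \cite{BLS,Lechner,Tanimoto12}. For massless models, Lechner, Schlemmer and Tanimoto \cite{LST} identified the deformation of field operators with a deformation by Longo-Witten endomorphisms \cite{LW} on the light rays. They also pointed out that the deformed algebra is much less accessible for positive mass.

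In the massive case one can proceed the other way around. One keeps the algebra and the translations of a chiral theory, and uses a semigroup of Longo-Witten endomorphisms for the translations in the second lightlike direction \cite{Tanimoto14,BT}. The massive free field arises in this way from the $U(1)$-current, and finding further semigroups is singled out as a challenge in \cite{Rehren}. The massive examples in these works have factorizing S-matrices.

The same picture underlies light-front quantization \cite{Dirac}. There one postulates that an interacting field is free on a light ray, that it generates the whole Hilbert space from the Fock vacuum, and that the interaction enters through a single Wick ordered Hamiltonian. In algebraic terms, the first two postulates say that a wedge has the same algebra as its horizon, and that this algebra is the free one. This is a theorem for free fields \cite{GLRV}. Its extension to interacting fields is the subject of light-front holography \cite{Schroer} and of a hypothesis in \cite{Wall}; see \cite{Driessler} for early structural results. In perturbation theory, light-front and covariant quantization agree \cite{ChangMa} up to a shift of the parameters, found by Burkardt \cite{Burkardt}. Beyond perturbation theory the question is delicate. Fitzpatrick, Katz and Walters \cite{FKW} found numerically that Burkardt's formula fails for $\phi^4_2$ at strong coupling, and proposed to match the two theories by Borel resummation. We know of no proof of equivalence at non-zero coupling.

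Here we prove all three postulates for the weakly coupled $\phi^4_2$ model. We first restrict the model to a light ray (Section~\ref{sec:ray}), and then show that nothing is lost in this restriction (Section~\ref{sec:equiv}).

We use the coordinates $x_\pm:=\frac12(x_0\pm x_1)$ and write the translations as $U(x)=e^{i(x_+P+x_-Q)}$. Thus $P,Q\geq0$, the Hamiltonian is $H=\frac12(P+Q)$, the squared mass is $PQ$, and the right wedge is $W=\{x_+>0>x_-\}$.

\begin{definition}
\begin{enumerate}
\item A Borchers triple $(\M,U,\Om)$ consists of a von Neumann algebra $\M$, a positive energy representation $U$ of $\Rl^2$ with $U(x)\M U(x)^*\subset\M$ for $x\in\overline W$, and a $U$-invariant unit vector $\Om$ which is cyclic and separating for $\M$. We write $\cong$ for unitary equivalence of triples.
\item A positive operator $Q$ commuting with $P$, with $Q\Om=0$, generates a Longo-Witten semigroup of $\M$ if $e^{-itQ}\M e^{itQ}\subset\M$ for all $t\geq0$.
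\end{enumerate}
\end{definition}

The light-front model lives on the Bose Fock space $\F$ over $\F_1:=L^2(\Rl_+,dp)$, with vacuum $\Om$ and particle number operator $N$. We put
\begin{align*}
P:=d\Gamma(p),\quad Q_0:=d\Gamma(1/p),\quad
b(x):=\int_0^\infty\frac{dp}{\sqrt{4\pi p}}\,e^{-ipx}a(p),\quad \chi(x):=b(x)+b(x)^*.
\end{align*}
The derivative $\chi'$ is the $U(1)$-current, and its half-line algebra is
\begin{align*}
\M_0:=\{e^{i\chi'(f)}: f\in C_c^\infty(\Rl_+,\Rl)\}''.
\end{align*}
The operator $Q_0$ generates a Longo-Witten semigroup of $\M_0$ \cite{LW}, and $(\M_0,e^{i(x_+P+m^2x_-Q_0)},\Om)$ is the Borchers triple of the free field of mass $m$ \cite{GLRV,Tanimoto14}. Let $q_0$ be the quadratic form of $Q_0$, so that $q_0=\int dx\,\wick{\chi(x)^2}$. On the space $\F_{\rm fin}$ of vectors in $\Dom q_0$ of finite particle number, we define the form $2\int dx\,\wick{\chi(x)^4}$ by
\begin{align}\label{eq:v}
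v(\Phi,\Psi):=2\sum_{r=1}^3\binom4r\int dx\,\langle b(x)^r\Phi,b(x)^{4-r}\Psi\rangle .
\end{align}
The terms $r=0,4$ are absent by conservation of $P$.

\begin{definition}
If the form $\mu^2q_0+\la v$ on $\F_{\rm fin}$ is positive and closable, the operator $Q_{\mu,\la}$ associated with its closure is called the light-front Hamiltonian.
\end{definition}

The Euclidean model is the infinite volume limit of the Gaussian measure with covariance $C=(-\Delta+m^2)^{-1}$, perturbed by $\la\int\wick{\phi^4}$. We fix $m>0$, Wick order with respect to $C$, write $\E$ for the expectation, and put
\begin{align}\label{eq:mu}
c(\la):=\E\big[\wick{\phi^2}(0)\big],\qquad \mu^2:=m^2+12\la\,c(\la).
\end{align}
The following facts are classical.

\begin{theorem}\label{thm:known}
There is $\la_1>0$ such that for $0\leq\la\leq\la_1$ the following holds.
\begin{enumerate}
\item {\rm\cite{GJS}} The measure exists and is even. It defines a Wightman field $\phi$ on a Hilbert space $\Hil$, with translations $U_\la$, a unique vacuum $\Om_\la$ and a mass gap.
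\item {\rm\cite{GJ4,Herbst}} For real test functions $g$ on $\Rl$ and some Schwartz norm $|\cdot|$, the time zero fields satisfy
\begin{align}\label{eq:pibound}
\pm\phi(0,g)\leq |g|\,(H+1),\qquad \pm\partial_0\phi(0,g)\leq H+\tfrac12\|g\|_2^2 .
\end{align}
Hence $x\mapsto\langle\Psi,\phi(x)\Psi\rangle$ is smooth for $\Psi\in C^\infty(H)$. For real $g\in C_c^\infty(\Rl^2)$, the operator $\phi(g)$ is $H$-bounded, preserves $C^\infty(H)$, and is essentially self-adjoint there. These operators generate a local net {\rm\cite{DF}}. With $\M_\la:=\{e^{i\phi(g)}:\supp g\subset W\}''$, the triple $(\M_\la,U_\la,\Om_\la)$ is a Borchers triple whose modular group is the boost group {\rm\cite{BW}}.
\item {\rm\cite[Ch.~12]{GJ}} For $k\leq3$, all moments of $\wick{\phi^k}(g)$ are bounded in terms of $\|g\|_1+\|g\|_4$. For polynomials $F$ in these variables and test functions $h$,
\begin{align}\label{eq:ibp}
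\E[\phi(h)F]=\E\big[\partial_{Ch}F-4\la\,\wick{\phi^3}(Ch)\,F\big],
\end{align}
where $\partial_u$ is the derivative in the direction $u$.
\item {\rm\cite{EMS}} There is $R>0$ such that $c(\la)$ and $\E[\phi(h)^2]$, $h\in C_c^\infty(\Rl^2)$, extend holomorphically to the disc $D_R:=\{\re\la^{-1}>R^{-1}\}$. In $D_R$, each of them differs from the first $n$ terms of its Feynman series by at most $B^{n+1}n!\,|\la|^n$, with $B$ independent of $n$.
\end{enumerate}
\end{theorem}

The second bound in \eqref{eq:pibound} expresses the positivity of $e^{\pm i\phi(0,g)}He^{\mp i\phi(0,g)}$. Its scale invariance will be important.

We will prove the following statements for all sufficiently small $\la\geq0$, with $\mu$ given by \eqref{eq:mu}:
\begin{itemize}
\item $(\M_\la,U_\la,\Om_\la)\cong(\M_0,\,e^{i(x_+P+x_-Q_{\mu,\la})},\,\Om)$ (Theorem~\ref{thm:main}).
\item For $\la>0$, the operator $Q_{\mu,\la}$ generates a Longo-Witten semigroup of the $U(1)$-current which yields a local net with particle production (Corollary~\ref{cor:production}).
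\end{itemize}
As in \cite{FKW}, Borel summation connects the two quantizations. We apply it only to the two-point function. The rest of the theory is then recovered by a variational argument and locality.

\section{The $\phi^4_2$ model on a light ray}\label{sec:ray}

In this section we show that $\Hil$ contains a copy of $\F$ on which the form of $Q$ is the light-front form. We fix $\la\in[0,\la_1]$, write $\Om$ for $\Om_\la$, and write points as $(x_+,x_-)$. The operators $P,Q$ are the generators of $U_\la$, and $q$ is the closed form of $Q$. We start with the forms $j(x):=\partial_+\phi(x,0)$ and $j(f):=\int dx\,f(x)j(x)$ on $C^\infty(H)$.

\begin{lemma}\label{lem:current}
Let $f\in C_c^\infty(\Rl,\Rl)$.
\begin{enumerate}
\item $\pm j(f)\leq\frac12P+\|f\|_2^2$. The form $j(f)$ defines a $P$-bounded operator which preserves $C^\infty(P)$ and is essentially self-adjoint on every core of $P$. For $a>0$, the form $e^{-aP}j(0)e^{-aP}$ is bounded.
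\item Let $j(f,s):=e^{isQ}j(f)e^{-isQ}$, with $\supp f\subset\Rl_+$ and $s\leq0$. Then $e^{ij(f,s)}\in\M_\la$, and $j(f,s)$ commutes on $C^\infty(P)$ with every $j(\tilde f)$, $\supp\tilde f\subset\Rl_-$.
\end{enumerate}
\end{lemma}
\begin{proof}
$i)$ In our coordinates, the second bound in \eqref{eq:pibound} is the case $\eps=1$ of
\begin{align*}
\pm\int dx\,f(x)\,\big((\partial_++\eps^2\partial_-)\phi\big)(x,-\eps^2x)\leq\tfrac12(P+\eps^2Q)+\|f\|_2^2 .
\end{align*}
The general case follows by applying the boost $(x_+,x_-)\mapsto(x_+/\eps,\eps x_-)$ and rescaling $f$. Letting $\eps\to0$ on $C^\infty(H)$ gives the bound. Since $i[P,j(f)]=-j(f')$, all iterated commutators with $P$ obey bounds of the same type, and Nelson's commutator theorem \cite[Sect.~X.5]{RS} applies.

By homogeneity, $\|(P+1)^{-1/2}j(f)(P+1)^{-1/2}\|\leq{\rm const}\,\|f\|_2$, and this extends to complex Schwartz functions. Let $E_k$ be the spectral projection of $P$ for $[k,k+1)$. Then $E_kj(0)E_l=E_kj(f)E_l$ whenever $\int dx\,f(x)e^{ipx}=1$ for $|p-k+l|\leq1$. Hence $\|E_kj(0)E_l\|^2\leq{\rm const}\,(k+1)(l+1)$, which gives the last claim.

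$ii)$ The operator $\int dt\,h(t)j(f,t)$ is the field $\partial_+\phi$ smeared with a multiple of $f\otimes h$. Let $h\geq0$ tend to $\delta_s$, with $\supp h\subset\Rl_-$, so that the test function is supported in $W$. As $Q$ commutes with $P$, these operators converge to $j(f,s)$ on $C^\infty(P)$, in all graph norms of powers of $P$. In particular they converge in the strong resolvent sense, and $e^{ij(f,s)}\in\M_\la$. In the same way $j(\tilde f)$ is a limit of fields localized in $-W$, and the commutativity follows from locality.
\end{proof}

Next we need an estimate in Fock space.

\begin{lemma}\label{lem:v}
There is a symmetric operator $Y$ on the vectors of finite particle number in $\F\ominus\Cl\Om$ such that
\begin{align*}
v(\Phi,\Psi)=\langle Q_0^{1/2}\Phi,\,Y\,Q_0^{1/2}\Psi\rangle,\qquad\Phi,\Psi\in\F_{\rm fin}.
\end{align*}
It commutes with $P$, changes the particle number by at most two, and has norm at most ${\rm const}\cdot n$ on vectors with at most $n$ particles. It is essentially self-adjoint.
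\end{lemma}
\begin{proof}
Let $\Psi$ have at most $n$ particles, and let $r\leq3$. We use Plancherel's theorem in $x$, and then the Cauchy-Schwarz inequality with the splitting $p^{-1/2}=p^{(1/r-1)/2}\,p^{-1/2r}$. Since $\int d^rp\,\delta(k-\sum p_i)\prod p_i^{1/r-1}=\Gamma(1/r)^r$ for all $k>0$, we obtain
\begin{align*}
\int dx\,\|b(x)^r\Psi\|^2\leq{\rm const}\int d^rp\,\prod_{i=1}^rp_i^{-1/r}\,\|a(p_1)\cdots a(p_r)\Psi\|^2\leq{\rm const}\cdot n^{r-1}q_0(\Psi).
\end{align*}
The last step uses $\prod p_i^{-1/r}\leq\frac1r\sum p_i^{-1}$. Inserting this in \eqref{eq:v} gives the existence of $Y$ and its bound. Translation invariance of $v$ implies that $Y$ commutes with $P$. Finally, $\|Y^k\Psi\|\leq B^{k+1}k!$ for some $B$ depending on $\Psi$, so every vector in the domain is analytic.
\end{proof}

From now on $Y$ denotes the closure. To compute correlation functions on the light ray, we use the Wick ordered Schwinger functions $\sigma_n(y_1,\dots,y_n):=\E[\wick{\phi(y_1)\cdots\phi(y_n)}]$, where $y_i$ are Euclidean points. Iterating \eqref{eq:ibp} gives
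\begin{align*}
\sigma_n(y_1,\dots,y_n)=\sum_\pi\E\prod_{I\in\pi}\Big(-\frac{4!\,\la}{(4-|I|)!}\,\wick{\phi^{4-|I|}}\Big(\prod_{i\in I}C(y_i-\cdot\,)\Big)\Big),
\end{align*}
where $\pi$ runs over the partitions of $\{1,\dots,n\}$ into sets of size at most four. Translates of $C$ are continuous in every $L^p$, $1\leq p<\infty$. So by Theorem~\ref{thm:known}~$iii)$, each $\sigma_n$ is bounded and continuous, including at coinciding points.

We will use two consequences. First, the expectation of a product of Wick powers at distinct points is a sum over partial pairings. Each pair contributes a factor $C$, and the unpaired fields contribute one factor $\sigma_r$. Second, by \eqref{eq:ibp}, the field equation $\Delta\phi=m^2\phi+4\la\wick{\phi^3}$ holds in such expectations.

\begin{proposition}\label{prop:form}
\begin{enumerate}
\item The Wightman functions of $j$ are those of $\chi'$. We may thus identify $\F$ with the subspace of $\Hil$ generated from $\Om$ by $j$, compatibly with $P$.
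\item $\F_{\rm fin}\subset\Dom q$, and $q=\mu^2q_0+\la v$ on $\F_{\rm fin}$.
\item There is a subspace $\DD\subset\F_{\rm fin}\cap\Dom Q^{3/4}$ whose vectors with at most $n$ particles are dense among all such vectors of $\F_{\rm fin}$ in the norm $(\|\cdot\|^2+q_0)^{1/2}$, for every $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\TT_n:=\{\zeta\in\Cl^n:0<\im\zeta_1<\dots<\im\zeta_n\}$. By the spectrum condition, the vector $\Psi(\zeta,\eta):=\phi(\zeta_1,\eta_1)\cdots\phi(\zeta_n,\eta_n)\Om$ is holomorphic on $\TT_n\times\TT_n$. The Euclidean points are those with $\eta=-\bar\zeta$, and we use $\zeta$ as a complex coordinate on the Euclidean plane. For $0<\eps<\frac12$ put
\begin{align*}
\Phi_\eps(\zeta):=(\partial_{\zeta_1}\cdots\partial_{\zeta_n}\Psi)(\zeta,-\eps^2\bar\zeta),\qquad
\Xi_{l,\eps}(\zeta):=(\partial_{\eta_l}\partial_{\zeta_1}\cdots\partial_{\zeta_n}\Psi)(\zeta,-\eps^2\bar\zeta).
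\end{align*}
Then
\begin{align}\label{eq:derivatives}
Q\Phi_\eps=-i\sum_l\Xi_{l,\eps},\qquad\frac{d\Phi_\eps}{d(\eps^2)}=-\sum_l\bar\zeta_l\,\Xi_{l,\eps}.
\end{align}
By Lemma~\ref{lem:current}~$i)$, $\Phi_\eps(\zeta)$ is a product of bounded operators applied to $\Om$, in which $\eps$ enters only through contractions $e^{iwQ}$, $\im w\geq0$, with $w\to0$. So it converges locally uniformly to the holomorphic function $\Phi(\zeta):=j(\zeta_1)\cdots j(\zeta_n)\Om$ as $\eps\to0$.

A real boost maps $(\zeta,-\eps^2\bar\zeta)$ to the Euclidean point $(\eps\zeta,-\eps\bar\zeta)$. Scalar products of the above vectors are therefore Euclidean expectations. Each variable $\zeta_l$ contributes a factor $\partial_{\zeta_l}[\phi(\eps\zeta_l)]$, except that in $\Xi_{l,\eps}$ this factor is replaced by
\begin{align}\label{eq:insertion}
-\big(m^2\phi+4\la\wick{\phi^3}\big)(\eps\zeta_l).
\end{align}
The variables $\zeta'$ of the left vector enter as the reflected points $\bar\zeta'$. We smear all variables with test functions in $C_c^\infty(\TT_n)$ and expand in partial pairings. For $\zeta\neq\zeta'$, the covariance $C_\eps$ between the points $\eps\zeta$ and $\eps\zeta'$ satisfies, locally uniformly,
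\begin{align}\label{eq:contractions}
C_\eps=O(|\log\eps|),\qquad
\partial_{\zeta'}C_\eps\to\frac1{4\pi(\zeta-\zeta')},\qquad
\partial_\zeta\partial_{\zeta'}C_\eps\to\frac{-1}{4\pi(\zeta-\zeta')^2}.
\end{align}
The derivative on an unpaired field can be moved to the test function. As $\sigma_r(\eps\,\cdot)$ is bounded and converges locally uniformly to a constant, terms with an unpaired differentiated field vanish in the limit, provided that no factor $C_\eps$ is undifferentiated.

In $\langle\Phi_\eps,\Phi_\eps\rangle$, only the complete pairings survive. The last limit in \eqref{eq:contractions} is the two-point function of $\chi'$, and $i)$ follows.

In $\langle\Xi_{l,\eps},\Xi_{l,\eps}\rangle$, at most three undifferentiated factors $C_\eps$ occur. For the smeared vectors, \eqref{eq:derivatives} thus gives
\begin{align}\label{eq:rates}
\|Q\Phi_\eps\|=O(|\log\eps|^{3/2}),\qquad\|\Phi_\eps-\Phi\|=O(\eps^2|\log\eps|^{3/2}).
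\end{align}
Taking $\eps^2=1/\Lambda$, we get $\|1_{Q>\Lambda}\Phi\|=O(\Lambda^{-1}\log^{3/2}\Lambda)$, so $\Phi\in\Dom Q^{3/4}$. Moreover $q(\Phi_\eps-\Phi_{\eps/2})=O(\eps^2|\log\eps|^3)$, so $\Phi_\eps\to\Phi$ in the form norm of $q$.

By the mean value property, each $\Phi(\zeta)$ is one of the smeared vectors. Let $\DD$ be the span of $\Om$ and all $\Phi(\zeta)$. By Wick's theorem, it is spanned by symmetric tensor products of functions $\sqrt p\,e^{ip\zeta_l}$ with distinct $\im\zeta_l>0$. These functions are total in $L^2(\Rl_+,(1+p^{-1})dp)$, which proves $iii)$.

It remains to compute $q(\Phi(\zeta'),\Phi(\zeta))$ as the limit of $\langle\Phi_\eps,Q\Phi_\eps\rangle$. There is only one insertion \eqref{eq:insertion}, so every differentiated field has to be paired. Unpaired fields of the insertion contribute $\sigma_1=\sigma_3=0$ or $\sigma_2(0,0)=c(\la)$, the latter in three ways. By \eqref{eq:derivatives}, the limit is therefore the Fock space expression
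\begin{align}\label{eq:limit}
\sum_l\big\langle\Phi(\zeta'),\,\chi'(\zeta_1)\cdots i\big(\mu^2\chi+4\la\wick{\chi^3}\big)(\zeta_l)\cdots\chi'(\zeta_n)\Om\big\rangle,
\end{align}
evaluated by Wick's theorem with the contractions \eqref{eq:contractions}.

On the other hand, consider
\begin{align*}
x\mapsto\big\langle\Phi(\zeta'),\big(\mu^2\wick{\chi(x)^2}+2\la\wick{\chi(x)^4}\big)\Phi(\zeta)\big\rangle.
\end{align*}
This is a rational function of order $x^{-2}$, in which each $\chi(x)$ contributes a factor $(4\pi(x-\zeta_l))^{-1}$ or $(4\pi(x-\bar\zeta'_l))^{-1}$. Terms with all poles in one half plane integrate to zero, so its integral is $(\mu^2q_0+\la v)(\Phi(\zeta'),\Phi(\zeta))$. Closing the contour in the upper half plane, the pole at $\zeta_l$ gives the $l$-th term of \eqref{eq:limit}. This proves $ii)$ on $\DD$. It extends to $\F_{\rm fin}$ by $iii)$, Lemma~\ref{lem:v}, and the closedness of $q$.
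\end{proof}

In particular, $\mu^2q_0+\la v$ is positive and closable. Positivity at the single value $\la=\la_1$ yields the stability bound
\begin{align}\label{eq:stability}
Y\geq-w_0
\end{align}
for some constant $w_0\geq0$. Note that $Y$ does not depend on $\la$.

\section{Equivalence of the two quantizations}\label{sec:equiv}

We abbreviate $\hat Q:=Q_{\mu,\la}$ and denote its closed form by $\hat q$. So far we know that $q$ extends $\hat q$. We have to exclude that $\Hil$ is larger than $\F$, and that the extension is proper.

Since $c(\la)$ is bounded, we may assume $\la$ so small that $\mu^2-\la w_0\geq m^2/2$. Then $\hat q\geq\frac12m^2q_0$. The forms $q$, $\hat q$ and $q_0$ are all reduced by the spectral projections of $P$. We call a vector {\em $P$-localized} if its spectral support for $P$ is a compact subset of $(0,\infty)$. On $\F\ominus\Cl\Om$, the operator $K:=PQ_0$ satisfies $K\geq N^2$, because $(\sum p_i)(\sum p_i^{-1})\geq n^2$ for $n$ particles, and $K=1$ on $\F_1$. On the spectral subspace of $P$ for a compact interval in $(0,\infty)$, the operator $Q_0^{-1}$ is bounded, and Lemma~\ref{lem:v} gives
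\begin{align*}
\hat q(\Psi)=\|(\mu^2+\la Y)^{1/2}Q_0^{1/2}\Psi\|^2 .
\end{align*}

\subsubsection*{The two-point function}

Fix a $P$-localized unit vector $\xi\in\F_1$, and let $G(k^2)$ be the Fourier transform of the Euclidean two-point function. By the K\"all\'en-Lehmann representation and Proposition~\ref{prop:form}~$i)$,
\begin{align}\label{eq:G}
G(s)=\langle\xi,(PQ+s)^{-1}\xi\rangle,\qquad s>0.
\end{align}
With $A:=m^2+sK^{-1}$, its light-front counterpart is
\begin{align}\label{eq:g}
\langle\xi,(P\hat Q+s)^{-1}\xi\rangle=g(\la,c(\la),s),\qquad
g(\la,c,s):=\big\langle\xi,\big(A+\la(Y+12c)\big)^{-1}\xi\big\rangle .
\end{align}
The coefficients of the formal expansion of $g$ in $\la$ are
\begin{align*}
g_n(c,s):=(-1)^n\big\langle\xi,A^{-1}\big((Y+12c)A^{-1}\big)^n\xi\big\rangle .
\end{align*}
The next lemma is the perturbative equivalence of \cite{ChangMa,Burkardt}. We include a proof to all orders, based on the electrical interpretation of Schwinger parameters.

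\begin{lemma}\label{lem:graphs}
As formal power series in $\la$, we have $G(s)=\sum_n\la^ng_n(c(\la),s)$.
\end{lemma}
\begin{proof}
Consider a connected graph $\Gamma$ without self-lines, with internal vertices $1,\dots,n$ and two external vertices $0$ and $n+1$ of valence one. Call a line {\em active} if it lies on a simple path from $0$ to $n+1$.

Given $\alpha_e>0$ for each line $e$, let $L$ be the Laplacian of $\Gamma$ with conductances $1/\alpha_e$, with row and column $n+1$ removed. It is positive definite. Insert $C(y)=\int_0^\infty\frac{d\alpha}{4\pi\alpha}e^{-m^2\alpha-|y|^2/4\alpha}$ and carry out the Gaussian integrals. At $k^2=s$, the Euclidean amplitude of $\Gamma$ becomes
\begin{align}\label{eq:amplitude}
(4\pi)^{n+1}\int\prod_e\frac{d\alpha_e}{4\pi\alpha_e}\,\frac{\exp\big(-m^2\sum_e\alpha_e-s(L^{-1})_{00}\big)}{\det L}.
\end{align}
The inactive lines form disjoint subgraphs, each attached to the active part at a single vertex. At a vertex with $r\geq2$ active legs, the sum over the attached subgraphs gives the series of $\binom4r\E[\wick{\phi^{4-r}}]$. This is $6c(\la)$, $0$ and $1$ for $r=2,3,4$. Hence $G$ is the sum over the graphs with only active lines for the interaction $\la(\wick{\phi^4}+6c\,\wick{\phi^2})$, with $c=c(\la)$.

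Now $g_n$ is the $n$-th term in the resolvent expansion of $m^2K+s$, perturbed by the form $2P\int dx\,(\wick{\chi^4}+6c\,\wick{\chi^2})$. By homogeneity we may evaluate it at total momentum $P=1$. We write each resolvent as $\int_0^\infty dt\,e^{-t(m^2K+s)}$, apply Wick's theorem, and symmetrize over the order of the vertices. This gives a sum over graphs with the same combinatorial coefficients as in the Euclidean expansion.

In such a graph the vertices carry times $t_0<t_u<t_{n+1}=0$, $1\leq u\leq n$. Each line carries a momentum $p_e>0$ towards its later endpoint. The graph is connected, since no internal vertex has only outgoing or only incoming lines. Let $\tau_e>0$ be the time difference along $e$, and $F_u$ the net momentum leaving $u$. The amplitude is
\begin{align*}
(4\pi)^{n+1}\int dt_0\cdots dt_n\,e^{st_0}\int\prod_e\frac{dp_e}{4\pi p_e}\,e^{-m^2\tau_e/p_e}\prod_{u=0}^n\delta(F_u-\delta_{u0}).
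\end{align*}
The integrands of the individual graphs are positive, so these rearrangements are permitted.

Substitute $\alpha_e:=\tau_e/p_e$. Then $dp_e/p_e$ becomes $d\alpha_e/\alpha_e$, and $F_u=-(Lt)_u$. The delta functions are Kirchhoff's equations for a unit current from $0$ to $n+1$. They fix $t_u=-(L^{-1})_{u0}$ and give the factor $1/\det L$. We thus obtain \eqref{eq:amplitude}, restricted to those $\alpha$ for which every line carries a non-zero current. For such $\alpha$, the inequalities $t_0<t_u<0$ hold by the maximum principle.

A line with non-zero current lies on a path from $0$ to $n+1$ along which $t$ increases strictly, so it is active. Conversely, the current through an active line is a rational function of $\alpha$. It does not vanish identically, as one sees by letting $\alpha_e\to\infty$ off a simple path through that line. So it is non-zero almost everywhere. The light-front amplitude therefore equals \eqref{eq:amplitude} if all lines are active, and vanishes otherwise.
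\end{proof}

\begin{proposition}\label{prop:oneparticle}
There is $\la_0>0$ such that $e^{itQ}\xi=e^{it\hat Q}\xi$ for all $0\leq\la<\la_0$, $\xi\in\F_1$ and $t\in\Rl$.
\end{proposition}
\begin{proof}
We may take $\xi$ as above and $\la>0$; for $\la=0$, the equality of \eqref{eq:G} and \eqref{eq:g} is immediate.

We first bound $g$ for complex $\la$. Fix $c_1$ larger than twice the constant $B$ of Theorem~\ref{thm:known}~$iv)$ for $c(\la)$. Decrease $R$ so that $w_0+12c_1\leq m^2/2R$. Let $|c|\leq c_1$ and $w=\la^{-1}$ with $\la\in D_R$. The numerical range of $wA+Y+12c$ consists of numbers $z=wa+y+12c$ with $a\geq m^2$ and $y\geq-w_0$, by \eqref{eq:stability}. These satisfy
\begin{align*}
\re z\geq\tfrac12m^2\re w,\qquad |\im z|\geq\tfrac12m^2|\im w|\quad\text{if }|\im w|\geq\re w .
\end{align*}
Hence $|z|\geq m^2|w|/3$. The same holds for the adjoint, so
\begin{align*}
\big\|\big(A+\la(Y+12c)\big)^{-1}\big\|\leq3/m^2 .
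\end{align*}
Thus $g$ is holomorphic in $\la\in D_R$ and $c$, and Lipschitz continuous in $c$. Since $A\geq m^2$ preserves the particle number, Lemma~\ref{lem:v} and the resolvent expansion give
\begin{align}\label{eq:gevrey}
|g_n|\leq B_1^{n+1}n!,\qquad\Big|g-\sum_{l<n}\la^lg_l\Big|\leq B_1^{n+1}n!\,|\la|^n,
\end{align}
uniformly in $s>0$, $|c|\leq c_1$ and $\la\in D_R$.

For real $h\in C_c^\infty(\Rl^2)$, write $[F]:=(2\pi)^{-2}\int d^2k\,|\hat h(k)|^2F(k^2)$. The function
\begin{align*}
d(\la):=\E[\phi(h)^2]-[g(\la,c(\la),\cdot)]
\end{align*}
is bounded and holomorphic on $D_R$. Let $S_n$ and $c_n$ be the sums of the first $n$ terms of the Feynman series of $\E[\phi(h)^2]$ and $c(\la)$, and consider the polynomial
\begin{align*}
d_n(\la):=S_n(\la)-\sum_{l<n}\la^l\,[g_l(c_n(\la),\cdot)].
\end{align*}
For a sufficiently large constant $B_2$, we have $|c_n|\leq c_1$ and $|d_n|\leq{\rm const}$ on the full disc $|\la|\leq(B_2n)^{-1}$, uniformly in $n$. By Lemma~\ref{lem:graphs}, $d_n$ vanishes to order $n$ at the origin. Schwarz's lemma gives $|d_n(\la)|\leq{\rm const}\,(B_2n|\la|)^n$ on this disc. On its intersection with $D_R$, the same bound holds for $d-d_n$, by Theorem~\ref{thm:known}~$iv)$ and \eqref{eq:gevrey}. Choosing $n$ as the integer part of $(eB_2|\la|)^{-1}$, we find
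\begin{align*}
|d(\la)|\leq{\rm const}\cdot\exp\big(-(eB_2|\la|)^{-1}\big),\qquad\la\in D_R .
\end{align*}
A bounded holomorphic function on a half plane which decays exponentially in all directions vanishes. So $d=0$; this is the uniqueness part of Nevanlinna's theorem \cite{Sokal}. As $h$ is arbitrary and $R$ does not depend on $h$ or $\xi$, the expressions \eqref{eq:G} and \eqref{eq:g} agree for all $s>0$ and all $\la$ below some $\la_0>0$.

We now work in a spectral subspace of $P$ for a compact interval in $(0,\infty)$ which contains $\xi$, and consider the strictly convex functional
\begin{align*}
\Psi\mapsto q(P^{1/2}\Psi)+s\|\Psi\|^2-2\re\langle\xi,\Psi\rangle .
\end{align*}
On $\Dom q$, it has its minimum $-G(s)$ at $(PQ+s)^{-1}\xi$. On the subspace $\Dom\hat q$, it has its minimum $-g(\la,c(\la),s)$ at $(P\hat Q+s)^{-1}\xi$. The two minima are equal, and hence so are the minimizers. Thus $(PQ+s)^{-1}\xi=(P\hat Q+s)^{-1}\xi$ for all $s>0$. Since $P$ commutes with $Q$ and $\hat Q$, the spectral theorem gives the claim.
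\end{proof}

\subsubsection*{Completeness of the light ray}

From now on $0\leq\la<\la_0$. Locality allows us to pass from $\F_1$ to the whole Hilbert space.

\begin{proposition}\label{prop:complete}
$\Hil=\F$ and $\M_\la=\M_0$.
\end{proposition}
\begin{proof}
We use the following form of the Reeh-Schlieder argument. Let $\mathcal S\subset\F\cap C^\infty(P)$ be a subspace which contains, with each vector, all its sufficiently small translates under $e^{ixP}$. Suppose that the translates of $\mathcal S$ are total in $\F$. Then $\mathcal S$ is a core for $P|_\F$. Indeed, a vector orthogonal to $(P+1)\mathcal S$ is orthogonal to all translates of this space by analyticity, and the translates of $\mathcal S$ span a core. If $\F$ is invariant under $U_\la$, the same holds with $H$ and $U_\la$ in place of $P$ and $e^{ixP}$.

Let $\supp f\subset\Rl_+$ and $s\leq0$, and let $X$ be a polynomial in currents $j(\tilde f)$ with $\supp\tilde f\subset\Rl_-$. The currents preserve $\F\cap C^\infty(P)$. By Lemma~\ref{lem:current} and Proposition~\ref{prop:oneparticle},
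\begin{align*}
j(f,s)X\Om=X\,e^{isQ}j(f)\Om\in\F .
\end{align*}
The vectors $X\Om$ form a core for $P|_\F$, and $j(f,s)$ is $P$-bounded. So $j(f,s)$ preserves $\F\cap C^\infty(P)$. By translation invariance this holds for all $f\in C_c^\infty(\Rl)$. Consequently
\begin{align*}
e^{isQ}j(f_1)\cdots j(f_n)\Om=j(f_1,s)\cdots j(f_n,s)\Om\in\F,\qquad s\leq0.
\end{align*}
As $Q\geq0$, analyticity gives $e^{isQ}\F\subset\F$ for all $s\in\Rl$. Thus $\F$ is invariant under $U_\la$, and the smeared fields $\partial_+\phi$ preserve $\F\cap C^\infty(H)$.

The mass gap implies $\ker P=\Cl\Om$, and $\phi(g)\Om\perp\Om$. Hence $\phi(g)\Om$ lies in the closed span of the vectors $P\phi(\tilde g)\Om$, which is contained in $\F$. For a polynomial $X$ in $\partial_+\phi$ localized spacelike to $\supp g$, we get $\phi(g)X\Om=X\phi(g)\Om\in\F$. These vectors $X\Om$ form a core for $H|_\F$. So $\phi(g)$ preserves $\F\cap C^\infty(H)$, and $\F=\Hil$ by cyclicity of the vacuum.

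By Lemma~\ref{lem:current}, $\M_0\subset\M_\la$. The boosts dilate the test functions of $j$, so $\M_0$ is invariant under the modular group of $\M_\la$. Since $\Om$ is cyclic for $\M_0$, Takesaki's theorem \cite[Thm.~IX.4.2]{Takesaki} gives $\M_0=\M_\la$.
\end{proof}

\subsubsection*{Identification of the Hamiltonian}

The last step is to show that $\hat Q$ also generates a Longo-Witten semigroup. Such a semigroup is determined by its action on $\F_1$.

\begin{lemma}\label{lem:domain}
$\Dom q\cap\Dom q_0=\Dom\hat q$.
\end{lemma}
\begin{proof}
The inclusion $\supset$ is known. For the converse, it suffices to treat $P$-localized vectors $\Psi\in\Dom q\cap\Dom q_0$. Subtracting the projection onto $\Dom\hat q$ with respect to the scalar product $q+1$, we may assume that $(q+1)(\Phi,\Psi)=0$ for all $\Phi\in\F_{\rm fin}$. We have to show that $\Psi=0$.

Let $\Psi_n:=1_{N\leq n}\Psi\in\F_{\rm fin}$. From $N^2\leq PQ_0$ we get $\|\Psi-\Psi_n\|=O(n^{-1})$. Lemma~\ref{lem:v} and Proposition~\ref{prop:form} give $q(\Psi-\Psi_n)=O(n)$. Therefore
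\begin{align*}
\|Q^{1/4}(\Psi-\Psi_n)\|^2\leq\|\Psi-\Psi_n\|\,q(\Psi-\Psi_n)^{1/2}\to0 .
\end{align*}
For $\Phi\in\DD\subset\Dom Q^{3/4}$ with at most $l$ particles, it follows that
\begin{align*}
q(\Phi,\Psi)=\lim_nq(\Phi,\Psi_n)=(\mu^2q_0+\la v)(\Phi,\Psi_{l+2}).
\end{align*}
By Proposition~\ref{prop:form}~$iii)$, this extends to all $\Phi\in\F_{\rm fin}$ with at most $l$ particles. Restrict to a spectral subspace of $P$ for a compact interval in $(0,\infty)$ which contains $\Psi$. There, $Q_0^{1/2}\Psi$ is orthogonal to the range of $\mu^2+\la Y+Q_0^{-1}$ on the vectors of finite particle number. This operator is strictly positive and essentially self-adjoint on these vectors, so the range is dense and $\Psi=0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $0\leq\la<\la_0$ and $\mu^2=m^2+12\la\,\E[\wick{\phi^2}(0)]$. Then the form $\mu^2q_0+\la v$ is positive and closable, and
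\begin{align*}
(\M_\la,U_\la,\Om_\la)\cong\big(\M_0,\,e^{i(x_+P+x_-Q_{\mu,\la})},\,\Om\big).
\end{align*}
The equivalence maps $\partial_+\phi(x,0)$ to the $U(1)$-current $\chi'(x)$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:form} and \ref{prop:complete}, it remains to show that $Q=\hat Q$.

The unitaries $V$ with $V\M_0V^*\subset\M_0$ form a semigroup which is strongly closed in the unitary group. For $t\geq0$, it contains $e^{-itQ}$ and $e^{-itQ_0}$. We use the following theorem \cite{ENZ}. If two positive operators $A_1,A_2$ on a separable Hilbert space have a densely defined form sum $A_1\dotplus A_2$, then
\begin{align*}
(e^{-itA_1/n}e^{-itA_2/n})^n\Psi\to e^{-it(A_1\dotplus A_2)}\Psi\quad\text{in }L^2_{\rm loc}(dt)
\end{align*}
for every $\Psi$. A subsequence then converges strongly for almost all $t$. Hence $Q\dotplus\delta Q_0$ generates a Longo-Witten semigroup for every $\delta>0$. By Lemma~\ref{lem:domain}, its form is $\hat q+\delta q_0$. As $q_0\leq2m^{-2}\hat q$, it converges to $\hat Q$ in the resolvent sense for $\delta\to0$. So $e^{-it\hat Q}\M_0e^{it\hat Q}\subset\M_0$ for $t\geq0$.

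Let $t\geq0$ and $f\in C_c^\infty(\Rl_+,\Rl)$. The self-adjoint operators
\begin{align*}
X:=e^{-itQ}j(f)e^{itQ},\qquad\hat X:=e^{-it\hat Q}j(f)e^{it\hat Q}
\end{align*}
are affiliated with $\M_0$, and $X\Om=\hat X\Om$ by Proposition~\ref{prop:oneparticle}. For $Z\in\M_0'$ we have
\begin{align*}
\langle Z\Om,X^{n+1}\Om\rangle=\langle ZX\Om,X^n\Om\rangle,
\end{align*}
and likewise for $\hat X$. As $\M_0'\Om$ is dense, induction gives $X^n\Om=\hat X^n\Om$ for all $n$. Both operators have a Gaussian distribution in $\Om$, so the exponential series converge, and $e^{iX}\Om=e^{i\hat X}\Om$. This means that $e^{-itQ}$ and $e^{-it\hat Q}$ agree on the vectors $e^{ij(f)}\Om$, which are total in $\F$. Hence $Q=\hat Q$.
\end{proof}

Thus the wedge algebra, its modular data, and the algebras of lightlike intervals on its horizon do not depend on the coupling constant. Moreover, the vectors of finite particle number are a form core for $Q$. The physical mass squared is therefore the infimum of $(\mu^2q_0+\la v)(P^{1/2}\Psi)$ over $P$-localized unit vectors $\Psi\in\F_{\rm fin}$. In particular, light-front computations with a cutoff on the particle number converge to it from above as the cutoff is removed.

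\begin{corollary}\label{cor:production}
For sufficiently small $\la>0$, the operator $Q_{\mu,\la}$ generates a Longo-Witten semigroup of the $U(1)$-current. The resulting Borchers triple defines a massive local net with a vacuum that is cyclic for every double cone, and with a non-vanishing amplitude for the production of four particles from two.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, the double cone algebras of this triple contain those of the $\phi^4_2$ model, and the two nets have the same scattering states. The S-matrix elements of the weakly coupled model between wave packets with distinct velocities have their Feynman series as asymptotic expansions \cite{EEF}. At order $\la^2$, the connected $2\to4$ amplitude is a non-zero constant on the mass shell \cite[Sect.~1]{Dorey}.
\end{proof}

We have not treated strong coupling or interactions of higher degree. Section~\ref{sec:ray} uses only parts $i)$--$iii)$ of Theorem~\ref{thm:known}, whereas Proposition~\ref{prop:oneparticle} needs Borel summability. Some restriction on the coupling is to be expected, since the numerical results of \cite{FKW} indicate that different $\phi^4_2$ models can have the same ratio $\mu^2/\la$. If this is so, then for such couplings either $\Hil$ is larger than $\F$ or $q$ is a proper extension of $\hat q$ in at least one of the models. It remains open which of these occurs, and at which coupling it first happens.

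\end{document}
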